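\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\hypersetup{colorlinks=true,citecolor=blue,linkcolor=blue,urlcolor=blue}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Cov}{\mathrm{Cov}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\tv}{\textsc{tv}}

\begin{document}

\title{The $n^{1/4}$ bound for the Swendsen--Wang dynamics\\ on general graphs from a warm start}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

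\begin{abstract}
The Swendsen--Wang (SW) dynamics for the ferromagnetic Ising model is conjectured to mix in $O(n^{1/4})$ steps on every $n$-vertex graph at every temperature. We prove this bound from a warm start, up to polylogarithmic factors, on every graph at almost every temperature. The excluded inverse temperatures have total measure at most $1/\log n$ with respect to $d\beta/\beta$, and the initial density may be quasi-polynomially large. We also show that at every temperature the dynamics mixes from a start of bounded density in $\widetilde O((n+\cC)^{1/4})$ steps, where $\cC$ is the heat capacity. The conjectured exponent therefore holds for such starts whenever the specific heat is bounded, including at critical points, and it cannot be lowered. The conjecture for worst-case initial configurations remains open.
\end{abstract}

\section{Introduction}

The ferromagnetic Ising model is the basic example of a spin system with a phase transition, and a standard test case for sampling algorithms. Let $G=(V,E)$ be a graph with $n\ge2$ vertices and let $\beta>0$ be the inverse temperature. A configuration $\sigma\in\Omega=\{-1,1\}^V$ has probability
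\begin{equation}\label{eq:ising}
\mu(\sigma)=\frac{e^{\beta M(\sigma)}}{Z(\beta)},
\end{equation}
where $M(\sigma)$ counts the edges whose endpoints agree. This is the $q$-state Potts model with $q=2$. Its \emph{heat capacity} is $\cC=\cC(\beta)=\Var_\mu(\beta M)$, and $\cC/n$ is its \emph{specific heat}.

Single-site Markov chains for $\mu$ slow down near a critical point and can need exponential time at low temperatures. The \emph{Swendsen--Wang (SW) dynamics}~\cite{SW} was designed to reduce this slowdown by flipping whole clusters. One step from $\sigma$ has two parts:
\begin{enumerate}
\item Open each edge whose endpoints agree, independently, with probability $1-e^{-\beta}$.
\item Give each connected component of the open edges, or \emph{cluster}, an independent uniform spin.
\end{enumerate}
Its transition matrix $P$ is reversible with respect to $\mu$~\cite{ES}.

On the complete graph the dynamics is well understood. Long, Nachmias, Ning and Peres~\cite{LNNP} showed that its mixing time is $\Theta(1)$ at high temperatures, $\Theta(n^{1/4})$ at the critical point and $\Theta(\log n)$ at low temperatures, where Blanca and Song~\cite{BS} proved cutoff. A conjecture usually attributed to Peres says that the critical complete graph is the worst case, so that $O(n^{1/4})$ steps suffice for all $G$ and $\beta$; see~\cite{GJ,BS,CJMYZ}. This is special to $q=2$, since for $q\ge3$ the dynamics can be exponentially slow~\cite{GoJe}.

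The bounds for general graphs are far from the conjecture. Guo and Jerrum~\cite{GJ} proved the first polynomial one. The recent analysis of the random-cluster Glauber dynamics by Feng, Guo and Zhang~\cite{FGZ}, together with Ullrich's comparison theorem~\cite{Ullrich}, bounds the relaxation time of $P$ by $O(n|E|)$. On graphs of bounded degree, the mixing time is $O(\log n)$ in the tree uniqueness region~\cite{BCCPSV} and in a fixed nonzero external field~\cite{CJMYZ}. Both of these hypotheses rule out critical slowing down.

In this paper we obtain the conjectured exponent on arbitrary graphs, for warm starts. A distribution $\nu$ is \emph{$W$-warm} if $\nu(\sigma)\le W\mu(\sigma)$ for all $\sigma$. For $W\ge1$ and $\varepsilon\in(0,1/2)$, let
\[
\tau_W(\varepsilon)=\min\big\{t\ge0:\ \|\nu P^t-\mu\|_{\tv}\le\varepsilon\text{ for every $W$-warm }\nu\big\}.
\]
This is the time needed by one stage of simulated annealing. It also controls the equilibrium autocorrelations of bounded observables. Throughout, $C$ and $c$ denote positive absolute constants that may change from line to line. Our main result is the following.

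\begin{theorem}\label{thm:main}
For every graph $G$ on $n$ vertices and every $A\ge1$ there is a set $B\subset(0,\infty)$ with $\int_B d\beta/\beta\le1/A$ such that, for all $\beta\notin B$, $W\ge1$ and $\varepsilon\in(0,1/2)$,
\[
\tau_W(\varepsilon)\le C\,(An)^{1/4}\log^6(nW/\varepsilon).
\]
\end{theorem}

With $A=\log n$, the set $B$ covers a vanishing fraction of every interval $[\beta,2\beta]$. Outside $B$, the dynamics goes from any quasi-polynomially warm start to quasi-polynomially small error in $\widetilde O(n^{1/4})$ steps. The set is explicit. It consists of those $\beta$ for which
\begin{equation}\label{eq:window}
Z\big((1+\lambda)\beta\big)\,Z\big((1-\lambda)\beta\big)\le e\,Z(\beta)^2
\end{equation}
fails with $\lambda=1/(2\sqrt{An})$.

Our second result has no exceptional temperatures. It bounds the speed of the dynamics by the heat capacity alone.

\begin{theorem}\label{thm:heat}
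For every graph $G$ on $n$ vertices and all $\beta>0$, $W\ge1$ and $\varepsilon\in(0,1/2)$,
\[
\tau_W(\varepsilon)\le C\Big(\frac{W(n+\cC)}{\varepsilon^2}\Big)^{1/4}\log^4(nW/\varepsilon).
\]
\end{theorem}

For example, the bubble condition, which is the usual criterion for mean-field critical behavior, implies the conjectured exponent.

\begin{corollary}\label{cor:bubble}
Fix $W$ and $\varepsilon$. If $G$ has maximum degree $\Delta$ and $(\beta\Delta)^2\sum_{u,v}\mu(\sigma_u\sigma_v)^2=\widetilde O(n)$, then $\tau_W(\varepsilon)=\widetilde O(n^{1/4})$. In particular this holds on every finite subgraph of $\mathbb Z^d$, $d\ge4$, for all $\beta\le\beta_c(\mathbb Z^d)$.
\end{corollary}

The slowdown found in~\cite{LNNP} is already present for warm starts, so the exponent in Theorem~\ref{thm:heat} is optimal.

\begin{proposition}\label{prop:lower}
On the complete graph with $\beta=2/n$ we have $\cC=O(n)$ and $\tau_2(c)\ge c\,n^{1/4}$.
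\end{proposition}

These results fall short of the full conjecture in three ways. They do not give $n^{1/4}$ from a worst-case configuration, they give a larger bound where $\cC$ is much larger than $n$, and they lose logarithmic factors.

We now describe the proof. We reveal the clusters of a stationary SW step one at a time, by scanning edges continuously. Given what has been revealed, the unexplored spins form an Ising model in a nonnegative field. Along this process we run a linear differential equation, which records how much the remaining field would have to change to compensate for a small bias in the scan. If $g$ is the growth rate of its solution, then the $L^2$ norm of $g$ controls the convergence of the dynamics. We bound the $L^1$ norm of $g$ through the heat capacity, and its $L^3$ norm through an exact formula for third cumulants, the GHS inequality and the Lee--Yang theorem. Interpolating between $L^1$ and $L^3$ gives the exponent $1/4$.

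Several ingredients come from earlier work. The exploration is a localization scheme in the sense of Chen and Eldan~\cite{CE}, and the SW dynamics was analyzed through a different localization of the edges in~\cite{CJMYZ}. Fluctuation bounds along cluster explorations go back to~\cite{AKN}. Our two functional inequalities are weak Poincar\'e inequalities~\cite{RW}, which were combined with localization to study warm starts in~\cite{HMRW}. We pass from the first to the second by Maz'ya's truncation method~\cite{Mazya}.

\begin{remark}
Li and Sokal~\cite{LS} proved that the relaxation time of the SW dynamics is at least of order $\cC/n$, when $\beta$ and the maximum degree are fixed; see~\cite{OS} for numerical work on how sharp this is. Theorem~\ref{thm:heat} is a bound in the opposite direction. Their result also shows that the heat capacity cannot be avoided: any proof of the conjecture at all temperatures would prove that $\cC=O(n^{5/4})$ on all such graphs.
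\end{remark}

\section{Preliminaries}

Our arguments contract vertices, so we allow arbitrary couplings $J_{uv}=J_{vu}\ge0$ on a set $V$ of at most $n$ vertices. Let
\[
H(\sigma)=\sum_{\{u,v\}}J_{uv}\sigma_u\sigma_v,\qquad \mu\propto e^{H},\qquad \cC=\Var_\mu(H).
\]
The SW dynamics opens an agreeing pair $\{u,v\}$ with probability $1-e^{-2J_{uv}}$. The model~\eqref{eq:ising} has $J_{uv}=\beta/2$ on the edges of $G$, and then $H=\beta M-\beta|E|/2$. We write $\mu(f)$ for the mean of $f$.

\subsection{The Dirichlet form}

Let $\sigma\sim\mu$ and let $\sigma'$ be obtained from $\sigma$ by one SW step. Given the clusters, $\sigma$ and $\sigma'$ are independent, and each gives the clusters independent uniform signs~\cite{ES}. Hence $P$ is positive semidefinite, and its Dirichlet form is
\[
\cE(f)=\mu\big(f\,(I-P)f\big)=\tfrac12\E\big[(f(\sigma)-f(\sigma'))^2\big]=\E\big[\Var(f(\sigma)\mid\text{clusters})\big].
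\]
Since $I-P^2\succeq I-P$,
\begin{equation}\label{eq:decay}
\Var_\mu(f)-\Var_\mu(Pf)\ge\cE(f).
\end{equation}
If $\nu$ is $W$-warm and $D\subseteq\Omega$, then by Cauchy--Schwarz
\begin{equation}\label{eq:warm}
|\nu P^t(D)-\mu(D)|^2\le W\,\Var_\mu(P^t\mathbf 1_D).
\end{equation}

\subsection{Correlation inequalities}

For $U\subseteq V$ and $h\in\R^U$, let $\mu^h$ be the law of $\xi\in\{-1,1\}^U$ proportional to $\exp\big(\sum_{\{u,v\}\subseteq U}J_{uv}\xi_u\xi_v+h\cdot\xi\big)$.

\begin{fact}[Griffiths~\cite{Griffiths}; GHS~\cite{GHS}]\label{fact:ghs}
If $h\ge0$, then under $\mu^h$ the spins have nonnegative means, nonnegative covariances and nonpositive joint third cumulants.
\end{fact}

\begin{fact}[Lee--Yang~\cite{LY}; Newman~\cite{Newman}]\label{fact:ly}
If $a\in[0,\infty)^U$, there are $\alpha_j>0$ with $\sum_j\alpha_j^{-2}<\infty$ such that $\mu^0(e^{\theta a\cdot\xi})=\prod_j(1+\theta^2/\alpha_j^2)$ for all $\theta\in\mathbb C$.
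\end{fact}

\subsection{The cluster exploration}

Draw $\sigma\sim\mu$. Represent each pair $\{u,v\}$ by an interval of length $J_{uv}$. If $\sigma_u=\sigma_v$, place on it an independent Poisson process of intensity $2$; otherwise leave it empty. The pairs that carry a point are the open edges of an SW step.

The \emph{exploration} finds the clusters without looking at $\sigma$. It maintains a list of completed clusters, an active cluster $K$ with a root $r$, and the set $U$ of remaining vertices. For $u\in U$, let $h_u$ be the total unscanned length of the intervals between $u$ and $K$. At each time we choose some $x\in U$ with $h_x>0$ and scan these intervals for $x$, so that $h_x$ decreases at unit speed. If we find a point, $x$ is \emph{absorbed}: it moves from $U$ to $K$, and each $h_u$ increases by $J_{xu}$. When $h=0$ on $U$, the cluster $K$ is complete. The first vertex of $U$ then becomes the new root $r$, with $K=\{r\}$ and $h_u=J_{ru}$.

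The \emph{rule} for choosing $x$ may depend on the past in any way, as long as $x$ changes a bounded number of times. The clusters found depend neither on the rule nor on the speed of scanning. Let $T\le\sum J_{uv}$ be the final time, $\cF_t$ the history up to time $t$, and $\mu_t$ the law of $\sigma$ given $\cF_t$. We write $\Var_t$ and $\Cov_t$ for variance and covariance under $\mu_t$. Put
\[
\xi_u=\sigma_r\sigma_u,\qquad H_t=\sum_{u\in U}h_u\xi_u+\sum_{\{u,v\}\subseteq U}J_{uv}\sigma_u\sigma_v .
\]

\begin{fact}\label{fact:post}
The law $\mu_t$ is proportional to $e^{H_t}$ on the configurations that are constant on $K$ and on each completed cluster. In particular, $(\xi_u)_{u\in U}$ has law $\mu^h$.
\end{fact}

\begin{proof}
Given $\sigma$, points are found at rate $1+\xi_x$. Scanning for time $dt$ without finding one multiplies the likelihood of $\sigma$ by $e^{-(1+\xi_x)dt}$, which lowers $h_x$ by $dt$. Finding one conditions on $\xi_x=1$. Choosing a new root changes neither $\mu_t$ nor $H_t$.
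\end{proof}

After contracting $K$ and each completed cluster, $\mu_t$ is therefore a model of the same kind as $\mu$. Its heat capacity is $\Var_t(H_t)$, and the rest of the exploration finds its clusters. So its SW Dirichlet form is $\cE_t(f)=\E[\Var_T(f)\mid\cF_t]$, which is a martingale starting at $\cE(f)$.

The letter $x$ always denotes the vertex being scanned. Let $m=\mu_t(\xi_x)\in[0,1]$, so that given $\cF_t$ absorptions occur at rate $1+m$. We say that a process $X_t$ has \emph{drift} $\phi_t$ if $X_t-\int_0^t\phi\,(1+m)\,dt$ is a martingale, and we write
\[
\cI[\phi]=\E\int_0^T\phi\,(1+m)\,dt .
\]
Thus $\cI[1]\le n$ is the expected number of absorptions. For a function $f$ on $\Omega$, let
\[
\nabla f=\mu_t(f\mid\xi_x=1)-\mu_t(f)=\frac{\Cov_t(f,\xi_x)}{1+m}.
\]
The martingale $\mu_t(f)$ jumps by $\nabla f$ at an absorption, and between absorptions it has derivative $-(1+m)\nabla f$. Hence $\Cov_t(f,f')$ has drift $-\nabla f\,\nabla f'$. In particular,
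\begin{equation}\label{eq:split}
\Var_\mu(f)=\cE(f)+\cI[(\nabla f)^2].
\end{equation}

\section{Proof of the main results}

Both theorems follow from one functional inequality.

\begin{theorem}\label{thm:nash}
Consider any couplings $J\ge0$ on at most $n$ vertices. If $f:\Omega\to[0,1]$ has variance $v>0$, then
\[
v^{5/4}\le C\,(n+\cC)^{1/4}\log^4(n/v)\,\cE(f).
\]
\end{theorem}

By~\eqref{eq:split}, we have to bound $\cI[(\nabla f)^2]$ in terms of $\cE(f)$. We do so with the following construction. A \emph{source} is a bounded adapted real process $s$. Its \emph{flow} is the vector $a\in\R^V$ that is reset to $0$ whenever a new root is chosen, and otherwise changes only in the scanned coordinate, according to
\begin{equation}\label{eq:flow}
\frac{da_x}{dt}=g,\qquad\text{where}\quad g=b+s,\qquad b=\nabla Y,\qquad Y=\sum_ua_u\xi_u .
\end{equation}
We call $g$ the \emph{rate} of the flow. Since $\xi=1$ on $K$, the coordinates of $a$ outside $U$ only add a constant to $Y$.

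Equation~\eqref{eq:flow} is linear with bounded coefficients and runs for a bounded time. So the flow is bounded, and optional stopping applies to all the martingales below. The coefficients are nonnegative by Fact~\ref{fact:ghs}, so $s\ge0$ implies $a,b,g\ge0$. Applying this to $s+s'$ and $s-s'$ shows that
\begin{equation}\label{eq:dom}
|s'|\le s\quad\Longrightarrow\quad|g'|\le g,
\end{equation}
where $g'$ is the rate for the source $s'$.

The first lemma relates $\cI[g^2]$ to the dynamics and $\cI[g]$ to the heat capacity.

\begin{lemma}\label{lem:linear}
For every exploration rule, every source $s$ and every $f:\Omega\to\R$:
\begin{enumerate}
\item[(a)] $\cI[s\,\nabla f]\le\cE(f)^{1/2}\,\cI[g^2]^{1/2}$;
\item[(b)] $\cI[g]\le(n+\cC)^{1/2}\,\cI[s^2]^{1/2}$.
\end{enumerate}
\end{lemma}

The second lemma bounds $\cI[g^3]$, with no polynomial dependence on $n$. Here the choice of the rule matters. From now on, $\eta=1/(8\log_2n)$.

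\begin{lemma}\label{lem:cubic}
Let $f:\Omega\to[0,1]$ and $\delta\in(0,1/4]$. There are an exploration rule and an adapted $\{0,1\}$-valued process $\chi$ such that $\cI[(1-\chi)(\nabla f)^2]\le\delta$, and such that the source $s=\eta\chi|\nabla f|$ satisfies
\[
\cI[g^3]\le C\eta^2\big(\Var_\mu(f)+\delta\big)\log^6(n/\delta).
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:nash}]
We may assume that $\cE(f)\le v/2$. Apply Lemma~\ref{lem:cubic} with $\delta=v/4$. By~\eqref{eq:split}, we have $v/4\le\cI[\chi(\nabla f)^2]\le v$, and so $\cI[s^2]\le\eta^2v$. Since $g\ge0$, Cauchy--Schwarz and Lemmas~\ref{lem:linear}(b) and~\ref{lem:cubic} give
\[
\cI[g^2]\le\cI[g]^{1/2}\,\cI[g^3]^{1/2}\le C(n+\cC)^{1/4}\eta^{3/2}v^{3/4}\log^3(n/v).
\]
Lemma~\ref{lem:linear}(a) for the signed source $s'=\eta\chi\nabla f$, together with~\eqref{eq:dom}, gives
\[
(\eta v/4)^2\le\cI[s'\,\nabla f]^2\le\cE(f)\,\cI[g^2].
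\]
Combine the two displays and use $\eta^{-1/2}\le C\log(n/v)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:heat}]
Fix $D\subseteq\Omega$, and let $v_t=\Var_\mu(P^t\mathbf 1_D)$, $\delta=\varepsilon^2/W$ and $\tau=C(n+\cC)^{1/4}\log^4(n/\delta)$. While $v_t\ge\delta$, Theorem~\ref{thm:nash} and~\eqref{eq:decay} give $v_t-v_{t+1}\ge v_t^{5/4}/\tau$. By convexity, $v_{t+1}^{-1/4}\ge v_t^{-1/4}+1/(4\tau)$. Hence $v_t\le\delta$ once $t\ge4\tau\delta^{-1/4}$, and~\eqref{eq:warm} finishes the proof.
\end{proof}

For Theorem~\ref{thm:main} we need exponential decay. We get it by applying Theorem~\ref{thm:nash} to the conditional laws $\mu_t$, whose heat capacities are controlled by~\eqref{eq:window}.

\begin{lemma}\label{lem:poincare}
Suppose that~\eqref{eq:window} holds for some $0<\lambda\le1/(2\sqrt n)$. Then for all $f:\Omega\to[0,1]$ and $\delta\in(0,1/4]$,
\[
\Var_\mu(f)\le C\lambda^{-1/2}\log^5(n/\delta)\,\cE(f)+\delta .
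\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\lambda=1/(2\sqrt{An})$ and let $B$ be the set where~\eqref{eq:window} fails. Write $F=\log Z$, so that $\cC(\beta)=\beta^2F''(\beta)$. The entropy of $\mu$ is $F-\beta F'$. It lies in $[0,n\log2]$ and has derivative $-\cC(\beta)/\beta$, so
\[
\int_0^\infty\cC(\beta)\,\frac{d\beta}{\beta}\le n\log 2 .
\]
By Taylor's formula,
\[
0\le F\big((1+\lambda)\beta\big)+F\big((1-\lambda)\beta\big)-2F(\beta)=\int_{-\lambda}^{\lambda}(\lambda-|z|)\,\frac{\cC((1+z)\beta)}{(1+z)^2}\,dz .
\]
The integral of this expression against $d\beta/\beta$ is at most $4\lambda^2n\log2\le1/A$. The expression exceeds $1$ on $B$, so $\int_Bd\beta/\beta\le1/A$.

Now let $\beta\notin B$, $\delta=\varepsilon^2/(2W)$ and $\tau=C\lambda^{-1/2}\log^5(n/\delta)$. With $v_t$ as in the previous proof, Lemma~\ref{lem:poincare} and~\eqref{eq:decay} give $v_{t+1}-\delta\le(1-1/\tau)(v_t-\delta)$. Hence $v_t\le2\delta$ for $t\ge\tau\log(1/\delta)$, and we conclude by~\eqref{eq:warm}.
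\end{proof}

It remains to prove the three lemmas. Lemma~\ref{lem:linear} is proved in Section~\ref{sec:flows}, Lemma~\ref{lem:cubic} in Section~\ref{sec:cubic} and Lemma~\ref{lem:poincare} in Section~\ref{sec:rare}. The appendices contain the proofs of Corollary~\ref{cor:bubble} and Proposition~\ref{prop:lower}.

\section{Identities for flows}\label{sec:flows}

\subsection{Proof of Lemma~\ref{lem:linear}}

Let $\phi$ and $\phi'$ be functions on $\Omega$ that change in time with derivatives $\gamma\xi_x$ and $\gamma'\xi_x$, where $\gamma$ and $\gamma'$ are adapted. Since $\Cov_t(\xi_x,\phi)=(1+m)\nabla\phi$, the drift of $\Cov_t(\phi,\phi')$ is
\[
\gamma\,\nabla\phi'+\gamma'\,\nabla\phi-\nabla\phi\,\nabla\phi' .
\]
This applies to $f$ with $\gamma=0$ and to $Y$ with $\gamma=g$. It also applies to $H_t$ with $\gamma=-1$, because at an absorption $H_t$ changes only by a constant on the new support. During the exploration of a cluster we therefore have the following drifts:
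\begin{align}
\Cov_t(f,Y)&:\quad s\,\nabla f, \label{eq:d1}\\
\Var_t(Y)&:\quad 2gb-b^2=g^2-s^2, \label{eq:d2}\\
\Cov_t(H_t,Y)&:\quad s\,(\nabla H_t+1)-g, \label{eq:d3}\\
\Var_t(H_t)&:\quad 1-(\nabla H_t+1)^2. \label{eq:d4}
\end{align}

Let $K_1,K_2,\dots$ be the clusters in the order found, $\zeta_j$ the spin of $K_j$, and $T_j$ the time at which $K_j$ is completed. Let $Y_j=\sum_{u\in U}a_u\xi_u$, evaluated at time $T_j$ before the reset. Then
\[
Y_j=\sum_{k>j}w_{jk}\,\zeta_j\zeta_k,
\]
where $w_{jk}$ is the sum of those $a_u$ with $u\in K_k$. The numbers $w_{jk}$ are $\cF_T$-measurable, and given $\cF_T$ the signs $\zeta_j$ are independent and uniform. So given $\cF_T$ the variables $Y_j$ are centered and orthogonal.

\begin{proof}[Proof of part (a)]
Let $\Gamma=\sum_jY_j$. The flow vanishes at the start of each cluster. Summing~\eqref{eq:d1} and~\eqref{eq:d2} over the clusters, we get
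\[
\cI[s\,\nabla f]=\E[f(\sigma)\Gamma],\qquad \E[\Gamma^2]=\E\sum_jY_j^2=\cI[g^2-s^2].
\]
Since $\E[\Gamma\mid\cF_T]=0$, we have $\E[f\Gamma]=\E[(f-\mu_T(f))\Gamma]\le\cE(f)^{1/2}\,\E[\Gamma^2]^{1/2}$.
\end{proof}

\begin{proof}[Proof of part (b)]
At time $T_j$ we have $h=0$. Flipping $\zeta_j$ then preserves $\mu_{T_j}$ and $H_{T_j}$ and changes the sign of $Y_j$. So $\Cov_t(H_t,Y)$ vanishes at the end of each cluster as well as at the start, and~\eqref{eq:d3} gives
\[
\cI[g]=\cI[s\,(\nabla H_t+1)].
\]
Since $H_0=H$ and $H_T=0$, equation~\eqref{eq:d4} gives $\cI[(\nabla H_t+1)^2]=\cC+\cI[1]\le\cC+n$. Now apply Cauchy--Schwarz.
\end{proof}

\subsection{Third cumulants}

For real $\theta$, define
\[
\Lambda(\theta)=\log\mu_t\big(e^{\theta(Y-\mu_t(Y))}\big),\qquad
\rho(\theta)=\frac{\mu^{h+\theta a}(\xi_x=1)}{\mu^{h}(\xi_x=1)}-1,
\]
where $a$ is restricted to $U$. Note that $\rho(0)=0$ and $\rho'(0)=b$. Let $\kappa=-\Lambda'''(0)$ be minus the third cumulant of $Y$.

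\begin{lemma}\label{lem:laplace}
During the exploration of a cluster, $\Lambda(\theta)$ has drift $\log(1+\rho(\theta))-\rho(\theta)+\theta g\rho(\theta)$. Consequently, if $s=0$ from a stopping time $S$ until the time $S'$ at which the active cluster is completed, then
\begin{equation}\label{eq:third}
\kappa_S=2\,\E\Big[\int_S^{S'}b^3\,(1+m)\,dt\ \Big|\ \cF_S\Big].
\end{equation}
\end{lemma}

\begin{proof}
First hold $a$ fixed. By Bayes' formula, $\nabla e^{\theta Y}=\rho(\theta)\,\mu_t(e^{\theta Y})$. So $\log\mu_t(e^{\theta Y})$ has drift $\log(1+\rho(\theta))-\rho(\theta)$, while $\mu_t(Y)$ has drift $0$. The growth of $a_x$ adds $\theta g\,(\mu^{h+\theta a}(\xi_x)-m)=\theta g\rho(\theta)(1+m)$ to the time derivative of $\Lambda(\theta)$. This proves the first claim.

Now let $g=b$, and write $\rho(\theta)=b\theta+b_2\theta^2+O(\theta^3)$. The coefficient of $\theta^3$ in the drift is $-bb_2+b^3/3+bb_2=b^3/3$. So $\kappa$ has drift $-2b^3$. At time $S'$ we have $h=0$, so $Y$ is symmetric about its mean and $\kappa=0$.
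\end{proof}

\section{The cubic estimate}\label{sec:cubic}

In this section we prove Lemma~\ref{lem:cubic}. We want to apply the GHS inequality to the field $h-a$, so we scan only where $h$ exceeds $a$. When this is no longer possible, we start a new flow.

Let $d=\lceil C_0\log(n/\delta)\rceil$, where $C_0$ is a large absolute constant, and let $L=\lceil5d\log n\rceil$. We explore each cluster in $L$ \emph{phases}, followed by a final stage. Let $s^{(k)}$ be the source that equals $\eta|\nabla f|$ during the $k$-th phase of each cluster and vanishes at all other times. Its flow $a^{(k)}$ is zero when phase $k$ begins. During phase $k$ we repeat the following step:
\begin{quote}
Take the first $x\in U$ with $h_x>a^{(k)}_x$, and scan it until it is absorbed or $h_x=a^{(k)}_x$.
\end{quote}
Thus $0\le a^{(k)}\le h$ on $U$ throughout the phase. The phase ends when $h=a^{(k)}$ on $U$, which takes at most $n^2$ such steps. After that, $a^{(k)}$ keeps evolving by~\eqref{eq:flow}, with zero source, until the cluster is completed. If the cluster is completed early, its remaining phases are empty. In the final stage we finish the cluster in any order.

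Let $\chi=1$ during the phases and $\chi=0$ during the final stages. Then $s=\sum_ks^{(k)}$, and by linearity $b=\sum_kb^{(k)}$.

\subsection{A single phase}

In this subsection we fix a phase, condition on the history at its start, and drop the superscript $k$. We write $\cI_*[\phi]$ for the conditional expectation of $\int\phi\,(1+m)\,dt$ over the phase. Let
\[
y=-\rho(-1),\qquad \Phi=\Lambda(-1)-\tfrac12\Var_t(Y).
\]
The fields $h+\theta a$ with $\theta\in[-1,0]$ are nonnegative during the phase. By Fact~\ref{fact:ghs}, $\rho$ is concave on $[-1,0]$ and $\mu^{h-a}(\xi_x=1)\ge1/2$. Therefore
\begin{equation}\label{eq:y}
0\le b\le y\le1/2 .
\end{equation}
We denote by $\Phi_*$, $\kappa_*$ and $a_*$ the values of $\Phi$, $\kappa$ and $a|_U$ at the end of the phase.

\begin{lemma}\label{lem:potential}
We have $\Phi_*\ge0$ and
\[
2\,\E[\Phi_*]+\cI_*\big[(g-y)^2+\tfrac23y^3\big]\le\cI_*[s^2].
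\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:laplace} and~\eqref{eq:d2}, the drift of $\Phi$ is
\[
\log(1-y)+y+gy-\frac{g^2-s^2}{2}\le\frac{s^2}{2}-\frac{(g-y)^2}{2}-\frac{y^3}{3}.
\]
Since $\Phi=0$ at the start of the phase, this gives the inequality.

At the end of the phase $h=a_*$. Let $\psi(\theta)=\log\mu^0(e^{\theta a_*\cdot\xi})$ and $\omega=-\psi'''$. Then $\Lambda(\theta)=\psi(1+\theta)-\psi(1)-\theta\psi'(1)$, and Taylor's formula gives
\begin{equation}\label{eq:omega}
\kappa_*=\omega(1),\qquad \Phi_*=\frac12\int_0^1\theta^2\,\omega(\theta)\,d\theta .
\end{equation}
By Fact~\ref{fact:ghs}, $\omega\ge0$ on $[0,1]$.
\end{proof}

By~\eqref{eq:third}, the contribution of the flow after the phase is determined by $\omega(1)$. Lemma~\ref{lem:potential} controls only an average of $\omega$. The Lee--Yang theorem lets us pass from the average to the endpoint.

\begin{lemma}\label{lem:endpoint}
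We have $\kappa_*\le Cd^2\big(\Phi_*+2^{-d}\|a_*\|_1\big)$.
\end{lemma}

\begin{proof}
By Fact~\ref{fact:ly},
\[
\omega(\theta)=-2\sum_j\big[(\theta+i\alpha_j)^{-3}+(\theta-i\alpha_j)^{-3}\big].
\]
So $\omega$ is analytic for $\operatorname{Re}\theta>0$. On the disc $|\theta-1|\le1/2$ we have $|\theta\pm i\alpha_j|^2\ge c(1+\alpha_j^2)$, and hence
\[
|\omega(\theta)|\le C\sum_j\frac{2}{1+\alpha_j^2}=C\,\psi'(1)\le C\|a_*\|_1 .
\]
Let $Q$ be the Taylor polynomial of $\omega$ at $1$ of degree $d$. By Cauchy's estimates, $|\omega-Q|\le C2^{-d}\|a_*\|_1$ on $[3/4,1]$. Expand $Q$ in the Legendre polynomials of this interval, which are bounded by $1$. The $i$-th coefficient is at most $4(2i+1)\int_{3/4}^1|Q|$ in absolute value. Thus
\[
\omega(1)=Q(1)\le4(d+1)^2\int_{3/4}^1|Q|\le Cd^2\Big(\int_{3/4}^1\omega+2^{-d}\|a_*\|_1\Big).
\]
The claim follows from~\eqref{eq:omega}, since $\omega\ge0$.
\end{proof}

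Next we show that each phase makes progress. Let $R$ be the number of vertices absorbed from the start of the phase until the cluster is completed. Let $R'\le R$ be the number absorbed during the phase, and let $p=\Pr(R\ge1)$. When the cluster is completed, the martingale $\mu_t(f)$ lies in $[0,1]$, and it takes one fixed value on the event $R=0$. Its variance at that time is thus at most $p$. Equivalently,
\begin{equation}\label{eq:remaining}
\E\int(\nabla f)^2\,(1+m)\,dt\le p,
\end{equation}
where the integral runs from the start of the phase until the cluster is completed. In particular, $\cI_*[s^2]\le\eta^2p$. The same argument gives~\eqref{eq:remaining} from the start of the final stage.

\begin{lemma}\label{lem:progress}
We have $\E[\log(1+R-R')]\le\big(1-\frac1{5\log n}\big)\,\E[\log(1+R)]$.
\end{lemma}

\begin{proof}
We first show that $R'$ has nearly the same law as $R$. Consider the field $h^-=h-a\ge0$ on $U$. It equals $h$ at the start of the phase. While $x$ is scanned, $h^-_x$ decreases at speed $1+g$. When $x$ is absorbed, each $h^-_u$ increases by $J_{xu}$. The phase ends exactly when $h^-=0$. So $(K,U,h^-)$ moves like an exploration of the whole remaining cluster, run at speed $1+g$. In such an exploration, absorptions would occur at rate
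\[
(1+g)\big(1+\mu^{h-a}(\xi_x)\big)=z\,(1+m),\qquad\text{where}\quad z=(1+g)(1-y)\ge1/2 .
\]
All the processes involved are functions of the past absorption times. Let $\Pr^-$ be the law of the phase when the absorption rate is $z(1+m)$ instead of $1+m$. The cluster found by an exploration does not depend on its rule or speed. Hence the law of $R'$ under $\Pr^-$ is the law of $R$ under $\Pr$.

The relative entropy of $\Pr$ with respect to $\Pr^-$, over the phase, is $\cI_*[z-1-\log z]\le\cI_*[(z-1)^2]$. By~\eqref{eq:y}, we have $0\le g\le y+s$ and $y\le1/2$, so
\[
(z-1)^2=(g-y-gy)^2\le2(g-y)^2+2g^2y^2\le2(g-y)^2+2y^3+s^2 .
\]
By Lemma~\ref{lem:potential}, the relative entropy is at most $4\,\cI_*[s^2]\le4\eta^2p$. Relative entropy bounds the squared Hellinger distance. So the laws $\pi$ of $R$ and $\pi'$ of $R'$ under $\Pr$ satisfy $\sum_i(\sqrt{\pi_i}-\sqrt{\pi'_i})^2\le4\eta^2p$.

Let $\ell(i)=\log(1+i)$. Both $\ell(R)$ and $\ell(R')$ have second moment at most $p\log^2n$. By Cauchy--Schwarz,
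\[
\E[\ell(R)-\ell(R')]=\sum_i\ell(i)\big(\sqrt{\pi_i}-\sqrt{\pi'_i}\big)\big(\sqrt{\pi_i}+\sqrt{\pi'_i}\big)\le4\eta p\log n=\frac{p\log2}{2}.
\]
The difference $\ell(R)-\ell(R')$ is nonnegative, and it is at least $\log2$ when $R'<R/2$. So $\Pr(R'<R/2)\le p/2$.

Therefore, with probability at least $p/2$, we have $R\ge1$ and $R-R'\le\lfloor R/2\rfloor$. On this event $\ell(R)-\ell(R-R')\ge\log(3/2)\ge2/5$. It follows that $\E[\ell(R-R')]\le\E[\ell(R)]-p/5$. Finally, $\E[\ell(R)]\le p\log n$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:cubic}}

Apply Lemma~\ref{lem:progress} to the $L$ phases of a cluster in turn. The probability that its final stage absorbs any vertex is at most $e^{-d}\log_2n$. There are at most $n$ clusters, so~\eqref{eq:remaining} gives
\[
\cI[(1-\chi)(\nabla f)^2]\le n\,e^{-d}\log_2n\le\delta,
\]
provided $C_0$ is large.

Now fix $k$, and consider the contribution of one cluster to $\cI[(b^{(k)})^3]$. Before phase $k$ it is zero. During phase $k$ it is at most $\frac32\cI_*[s^2]$, by~\eqref{eq:y} and Lemma~\ref{lem:potential}. After phase $k$ it equals $\E[\kappa_*]/2$, by~\eqref{eq:third}. During the phase $g^{(k)}\le y+s\le1$, so $\E\|a_*\|_1\le\cI_*[1]$. Lemmas~\ref{lem:potential} and~\ref{lem:endpoint} then give $\E[\kappa_*]\le Cd^2(\cI_*[s^2]+2^{-d}\cI_*[1])$. Summing over the clusters,
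\[
\cI[(b^{(k)})^3]\le Cd^2\big(\cI[(s^{(k)})^2]+2^{-d}n\big).
\]
We have $b^3\le L^2\sum_k(b^{(k)})^3$ and $g^3\le4b^3+4s^2$. Hence
\[
\cI[g^3]\le CL^2d^2\big(\cI[s^2]+L\,2^{-d}n\big).
\]
By~\eqref{eq:split}, $\cI[s^2]\le\eta^2\Var_\mu(f)$. For large $C_0$ we have $L\,2^{-d}n\le\eta^2\delta$. Since $L^2d^2\le C\log^6(n/\delta)$, the lemma follows. \qed

\section{Exponential convergence}\label{sec:rare}

In this section we prove Lemma~\ref{lem:poincare}. Theorem~\ref{thm:nash} is weak for functions supported on rare events. We therefore run the exploration until such an event stops being rare, and apply the theorem at that time. Any fixed rule will do. We first check that the heat capacity is unlikely to become large along the way.

\begin{lemma}\label{lem:tail}
Suppose that~\eqref{eq:window} holds with $0<\lambda\le1/(2\sqrt n)$, and let $\delta\in(0,1/4]$. With probability at least $1-\delta$, we have $n+\Var_t(H_t)\le C\lambda^{-2}\log^2(1/\delta)$ for all $t$.
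\end{lemma}

\begin{proof}
Let $N_t\le n$ count the absorptions up to time $t$, and let $A_t=\int_0^t(1+\xi_x)\,dt$. Given $\sigma$, the process $N_t-A_t$ is a martingale. Put
\[
X=H(\sigma)-\mu(H)+N_T-A_T .
\]
On the support of $\mu_t$, the function $H-A_t$ differs from $H_t$ by an $\cF_t$-measurable constant. The increment of $N-A$ after time $t$ has mean zero given $\sigma$ and $\cF_t$. Hence
\[
\Var_t(H_t)\le\Var(X\mid\cF_t)\le\E[X^2\mid\cF_t].
\]

Let $\theta=\pm\lambda$. We have $\E[(1+\theta)^{N_T}e^{-\theta A_T}\mid\sigma]=1$ and $1+\theta\ge e^{\theta-\theta^2}$, so $\E[e^{\theta(N_T-A_T)}\mid\sigma]\le e^{\lambda^2n}\le e$. The two numbers $\mu(e^{\pm\lambda(H-\mu(H))})$ are at least $1$ by Jensen's inequality, and their product is at most $e$ by~\eqref{eq:window}. Thus $\E[e^{\lambda|X|}]\le2e^2\le15$.

By Doob's inequality, with probability at least $1-\delta$ we have $\E[e^{\lambda|X|}\mid\cF_t]\le15/\delta$ for all $t$. The function $\log^2(e+\cdot)$ is concave on $[0,\infty)$, so on this event $\lambda^2\,\E[X^2\mid\cF_t]\le\log^2(e+15/\delta)$. Finally, $n\le\lambda^{-2}$.
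\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:poincare}]
Let $\mathcal G$ be the event in Lemma~\ref{lem:tail}, with $\delta'=\delta/48$ in place of $\delta$. Let $\tau=C\lambda^{-1/2}\log^5(n/\delta)\ge1$. On $\mathcal G$, Theorem~\ref{thm:nash} for the model $\mu_t$ shows that every $\phi:\Omega\to[0,1]$ satisfies
\begin{equation}\label{eq:weak}
\Var_t(\phi)\le\tfrac1{64}+\tau\,\cE_t(\phi).
\end{equation}

Suppose first that $f:\Omega\to[0,1]$ has $\mu(f>0)\le1/2$. For $k\in\mathbb Z$, let
\[
D_k=\{f>2^k\},\qquad p_k=\mu(D_k),\qquad f_k=\min\{1,(2^{-k}f-1)_+\}.
\]
Let $S$ be the first time at which $\mu_t(D_k)\ge1/4$, or $T$ if there is none. An absorption conditions on an event of probability at least $1/2$, so it at most doubles $\mu_t(D_k)$. Since also $p_k\le1/2$, we have $\mu_S(D_k)\le1/2$. The function $f_k$ vanishes outside $D_k$, so Cauchy--Schwarz gives $\mu_S(f_k^2)\le2\Var_S(f_k)$.

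The event $\mu_S(D_k)\ge1/4$ has probability at most $4p_k$. On this event we use~\eqref{eq:weak}, unless $\mathcal G$ fails. Outside this event $S=T$, and so $\Var_S(f_k)=\cE_S(f_k)$. Taking expectations and using $\E[\cE_S(f_k)]=\cE(f_k)$, we obtain
\[
p_{k+1}\le\mu(f_k^2)\le\frac{p_k}{8}+2\tau\,\cE(f_k)+2\delta' .
\]
The functions $2^kf_k$ are nondecreasing functions of $f$ that sum to $f$, so $\sum_k4^k\cE(f_k)\le\cE(f)$. Let $\Sigma=\sum_{k<0}4^kp_k$, and note that $p_0=0$. Multiplying the last display by $4^k$ and summing over $k<0$ gives
\[
\frac{\Sigma}{4}\le\frac{\Sigma}{8}+2\tau\,\cE(f)+\frac{2\delta'}{3}.
\]
Hence $\mu(f^2)\le4\Sigma\le64\tau\,\cE(f)+24\delta'$.

For a general $f:\Omega\to[0,1]$, subtract a median and apply this bound to the positive and negative parts. Their Dirichlet forms sum to at most $\cE(f)$, so $\Var_\mu(f)\le64\tau\,\cE(f)+\delta$.
\end{proof}

\appendix

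\section{Proof of Corollary~\ref{cor:bubble}}

Let $\Gamma$ be the matrix with entries $\Gamma_{uv}=\mu(\sigma_u\sigma_v)$. Lebowitz's inequality~\cite{Lebowitz} states that, in zero field,
\[
\Cov_\mu(\sigma_u\sigma_v,\sigma_w\sigma_z)\le\Gamma_{uw}\Gamma_{vz}+\Gamma_{uz}\Gamma_{vw}.
\]
The matrix $J$ has operator norm at most $\beta\Delta/2$. Summing over pairs of edges,
\[
\cC\le\tfrac12\operatorname{tr}(J\Gamma J\Gamma)\le\frac{(\beta\Delta)^2}{8}\sum_{u,v}\Gamma_{uv}^2 .
\]
The first claim now follows from Theorem~\ref{thm:heat}. For a subgraph of $\mathbb Z^d$ and $\beta\le\beta_c(\mathbb Z^d)$, Griffiths' inequalities and the infrared bound~\cite{FSS,Sokal} give $\Gamma_{uv}=O_d(|u-v|^{2-d})$ for $u\ne v$. If $d\ge4$, then $\sum_v\Gamma_{uv}^2=O_d(\log n)$ for every $u$. \qed

\section{Proof of Proposition~\ref{prop:lower}}

Here $J_{uv}=1/n$. Let $S=\sum_u\sigma_u$. It is classical that $S/n^{3/4}$ converges, together with its moments, to the law with density proportional to $e^{-z^4/12}$; see~\cite{EN}. Since $H=(S^2-n)/(2n)$, we get $\cC=O(n)$. Also, $f=\min\{1,S^2/n^{3/2}\}$ has variance at least $c$.

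Let $K$ be the cluster of a fixed vertex. Given $K$, the remaining spins form the same model on $n-|K|$ vertices. The expected sum of the squared sizes of the other clusters is the second moment of the sum of these spins. By Griffiths' inequalities and his mean-field bound~\cite{Griffiths}, it is at most $\min\{Cn^{3/2},\,n^2/|K|\}$. Therefore
\[
\cE(f)\le n^{-3}\cE(S^2)=2n^{-3}\,\E\sum_{j\ne k}|K_j|^2|K_k|^2\le C\,\E\min\{1,|K|/\sqrt n\}.
\]
Given $\sigma$, the size of $K$ is dominated by the total progeny of a binomial branching process with mean at most $1+|S|/n$. The standard tail bound for such a process gives $\Pr(|K|\ge i\mid\sigma)\le C(i^{-1/2}+|S|/n)$. Summing over $i\le\lceil\sqrt n\rceil$ and using $\E|S|\le Cn^{3/4}$, we find that $\cE(f)\le Cn^{-1/4}$.

The eigenvalues of $P$ lie in $[0,1]$, so $\Cov_\mu(f,P^tf)\ge\Var_\mu(f)-t\,\cE(f)$. The distribution $\nu\propto(1+f)\mu$ is $2$-warm, and for $t\le c\,n^{1/4}$ it satisfies
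\[
\|\nu P^t-\mu\|_{\tv}\ge\nu(P^tf)-\mu(f)=\frac{\Cov_\mu(f,P^tf)}{1+\mu(f)}\ge c.
\]
This proves the proposition. \qed

\end{document}
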